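\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb,hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\numberwithin{equation}{section}

\def\C{{\mathbb C}}
\def\N{{\mathbb N}}
\def\R{{\mathbb R}}
\def\cN{{\mathcal N}}
\def\re{\operatorname{Re}}
\def\im{\operatorname{Im}}

\title[Double wells and analytic continuation]{Double wells and the analytic continuation of eigenvalues}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Since the work of Bender and Wu it has been expected that, in the absence of symmetry, the eigenvalues of a one-dimensional Schr\"odinger operator $-\partial_x^2+V+gW$ are branches of a single analytic function of the coupling constant $g$. Proofs have been given for special equations. We establish this property for an arbitrary locally integrable potential $V$ with discrete spectrum bounded below, as soon as the relatively small perturbation $W$ has, at some level, exactly two wells with different classical means. On a compact interval this covers an explicit open dense set of non-monotone perturbations. If $W$ has a single, nondegenerate, critical point inside the interval, then the property holds for all $V$ if and only if $W$ is not symmetric.
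\end{abstract}

\maketitle

\section{Introduction}

The eigenvalues $\lambda_0(g)<\lambda_1(g)<\dots$ of a Sturm--Liouville operator
\begin{equation}\label{pencil}
H(g)=-\partial_x^2+V(x)+g\,W(x)
\end{equation}
are analytic functions of the real parameter $g$, and their graphs never meet. Bender and Wu \cite{BW} found, by formal asymptotics and computation, that for the quartic oscillator all the eigenvalues of a given parity turn into one another when $g$ becomes complex. This has come to be regarded as the general behavior of such families (see \cite[\S 7.5]{BO}, and \cite{HG,Shanley} for numerical studies of other equations). The problem is to prove it, that is, to show that the \emph{spectral curve}
\[
X=\{(g,\lambda)\in\C^2\mid \lambda \text{ is an eigenvalue of } H(g)\}
\]
is irreducible.

The rigorous study of the quartic oscillator goes back to Simon \cite{Simon}, and the prediction of Bender and Wu was proved by Eremenko and Gabrielov \cite{EG}. Their method was extended to other families in \cite{EG2,AG}. It rests on Nevanlinna's theory and requires a polynomial potential. For Mathieu's equation the corresponding theorem is due to Sch\"afke (see \cite{MSW}). Djakov and Mityagin \cite{DjM} carried his argument over to certain tridiagonal matrices, using explicit perturbation coefficients. In all these results the unperturbed operator has a very particular form.

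We give here a criterion which depends on $W$ alone. Let $V$ be any locally integrable potential for which $H(0)$ is bounded below with discrete spectrum, and let $W$ be a $C^1$ function which is infinitesimally form bounded with respect to $H(0)$. We show that $X$ is irreducible whenever, at some regular level $w$, the classically allowed region $\{W\le w\}$ consists of exactly two wells on which the time averages of $W$ are different.

The mechanism is the following. For large real $g$ each well has its own eigenvalues, and the two families move with different velocities, so that they cross. The true eigenvalues follow them very closely but cannot cross. Hurwitz's theorem then forces a pair of square root branch points next to each crossing. The link between avoided crossings and complex branch points is familiar in physics (see for instance \cite{HeS}). What we add is that such a crossing occurs between $\lambda_n$ and $\lambda_{n+1}$ for \emph{every} large $n$, and that no finite set of eigenvalues can stay apart from the others. The variable $x$ remains real throughout, which is why $V$ needs no regularity.

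Section \ref{sectcurve} fixes the setting and shows that each irreducible component of $X$ carries infinitely many of the $\lambda_n$. Section \ref{sectwell} contains the semiclassical facts that we need about one well, and in Section \ref{secttunnel} we construct the branch points. The main result, Theorem \ref{main}, is proved in Section \ref{sectmain}. We also show there that on a compact interval the monodromy group contains all even permutations of finite support, so that the $\lambda_n$ are algebraically independent functions. In Section \ref{sectgeneric} we verify the criterion for generic non-monotone $W$, and we prove that for $W$ with one nondegenerate critical point symmetry is the only obstruction. Section \ref{sectrems} discusses the sharpness of the hypothesis and the cases that we do not settle, notably that of monotone $W$.

\section{The spectral curve}\label{sectcurve}

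Let $I\subset\R$ be an interval, bounded or not, and let $V$ be a real function integrable on every compact subinterval of $I$. At each endpoint which belongs to $I$ we impose a Dirichlet or a real Robin condition. Consider the form
\[
q[u]=\int_I\big(|u'|^2+V|u|^2\big)\,dx+\sum_e h_e|u(e)|^2 ,
\]
the sum being over the Robin endpoints. It is defined on the functions $u\in H^1(I)$ which have compact support in $I$ and vanish at the Dirichlet endpoints. We make two standing assumptions.

\begin{itemize}
\item[(H1)] The form $q$ is bounded below, and the selfadjoint operator defined by its closure (still denoted $q$) has compact resolvent.
\item[(H2)] The function $W\in C^1(I)$ is real, nonconstant and bounded below. For every $\epsilon>0$ there is $C_\epsilon$ such that $\int|W||u|^2\le\epsilon\, q[u]+C_\epsilon\|u\|^2$.
\end{itemize}

On a compact interval they hold for all real $V\in L^1$ and all real nonconstant $W\in C^1$. On $\R$ they hold if $W\in C^1$ is nonconstant and bounded below, and $V/(1+|W|)\to+\infty$ at infinity. Adding constants to $V$ and $W$ changes $X$ by an affine map, so we assume in Sections \ref{sectcurve}--\ref{sectmain} that
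\[
q\ge0,\qquad \inf W=0 .
\]

Put $q_g[u]=q[u]+g\int W|u|^2$. These forms define an entire family $H(g)$ of type (B) with compact resolvent \cite[VII.4]{Kato}. Using Riesz projections one sees that, near each of its points, $X$ is the zero set of a monic polynomial in $\lambda$ with coefficients holomorphic in $g$. Thus $X$ is an analytic curve in $\C^2$, and each of its irreducible components has the same local description. If $u$ is a normalized eigenvector then $\lambda=q_g[u]$. Hence on $X$ one has
\begin{equation}\label{numrange}
\im\lambda\ge0\ \text{ if }\ \im g\ge0,\qquad\quad \re\lambda\ge -C_R\ \text{ if }\ |g|\le R .
\end{equation}

For real $g$ the operator $H(g)$ is selfadjoint with separated boundary conditions, so its eigenvalues $\lambda_n(g)$, $n\in\N=\{0,1,\dots\}$, are simple (see \cite{Zettl}). If $\psi_n$ is the real normalized eigenfunction, then
\begin{equation}\label{FH}
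\lambda_n'(g)=\int W\psi_n^2\,dx>0 .
\end{equation}
The graph $\Gamma_n=\{(g,\lambda_n(g))\mid g\in\R\}$ is a connected subset of the smooth part of $X$. It is therefore contained in one irreducible component and meets no other.

For later use we recall the localization formula. Multiplication by a bounded real Lipschitz function $\phi$ preserves the form domain, and for real $g$
\begin{equation}\label{IMS}
q_g[\phi u]=\re q_g(u,\phi^2u)+\int\phi'^2|u|^2\,dx .
\end{equation}

In the next lemma one has to allow for eigenvalues escaping to infinity at finite complex $g$. We deal with this by the argument of Aupetit's scarcity theorem \cite{Aupetit}. The idea of summing the eigenvalues over a component goes back to Sch\"afke.

\begin{lem}\label{infinite}
Every irreducible component of $X$ contains $\Gamma_n$ for infinitely many $n$.
\end{lem}

\proof Let $Y$ be a component, and suppose that $\cN=\{n\mid\Gamma_n\subset Y\}$ has finite cardinality $N\ge0$. Fix a disc $D=\{|g|<R\}$, let $C=C_R+1$, and put for $g\in D$
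\[
Z(g)=\{(\lambda+C)^{-1}\mid (g,\lambda)\in Y\}\cup\{0\}.
\]
By \eqref{numrange} the nonzero elements of $Z(g)$ have positive real part and modulus at most $1$. The graph of $Z$ is closed in $D\times\C$, so the function
\[
\delta(g)=\max\Big\{\prod_{i<j}|z_i-z_j|\ \Big|\ z_0,\dots,z_{N+1}\in Z(g)\Big\}
\]
is upper semicontinuous. Suppose that $\delta(g_0)>0$ and choose points $z_i$ realizing the maximum. By Puiseux's theorem there are an integer $p\geq 1$ and holomorphic germs $z_i(s)\in Z(g_0+s^p)$ with $z_i(0)=z_i$; if $z_i=0$ we take $z_i(s)=0$. Then
\[
\log\delta(g_0+s^p)\ge\sum_{i<j}\log|z_i(s)-z_j(s)|,
\]
with equality at $s=0$. Averaging over small circles shows that $\log\delta$ satisfies the submean inequality. For real $g$ the set $Z(g)$ has only $N+1$ elements, so $\log\delta=-\infty$ on a segment. A segment is not polar \cite{Ransford}, hence $\delta=0$ on $D$. As $R$ is arbitrary, every fiber of $Y$ has at most $N$ points. In particular $N\ge1$.

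Let $U\subset D$ be the set over which the fiber has exactly $N$ points. By the local description of $Y$, each point of a fiber has at least one point of every nearby fiber close to it. So $U$ is open, and over $U$ the nonzero elements $z_1,\dots,z_N$ of $Z(g)$ are locally holomorphic in $g$. The function
\[
\prod_i z_i\prod_{i<j}(z_i-z_j)^2
\]
is holomorphic without zeros on $U$. Since the graph of $Z$ is closed, it tends to $0$ at every boundary point of $U$ in $D$. Rad\'o's theorem states that a continuous function which is holomorphic off its zero set is holomorphic. Applied to the extension by zero, it shows that $D\setminus U$ is discrete.

The elementary symmetric functions of the $z_i$ are bounded, so they extend holomorphically to $D$. The product $\prod z_i$ has no zero in $D$. Otherwise there would be a holomorphic germ $z(s)$ with $z(0)=0$ and $\re z(s)>0$ for $s\ne0$, against the minimum principle. Therefore $\sum(z_i^{-1}-C)$ is holomorphic in $D$. Letting $R\to\infty$, we find that
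\[
S(g)=\sum_{n\in\cN}\lambda_n(g)
\]
extends to an entire function. By \eqref{numrange}, $\im S$ is a nonnegative harmonic function in the upper half-plane, and it vanishes on $\R$. It is thus a multiple of $\im g$, and $S$ is affine.

The min-max principle, with test functions supported in an interval where $W<\epsilon$, shows that $\lambda_n(g)/g\to0$ as $g\to+\infty$. Hence $S$ is constant, which contradicts \eqref{FH}.
\endproof

\section{Semiclassical behavior in one well}\label{sectwell}

In this section $K\subset I$ is a compact interval, and $H_K(g)$ denotes the operator \eqref{pencil} on $K$ with fixed Dirichlet or real Robin conditions. Its eigenvalues $\mu_m(g)$ are simple. We write $g=k^2$ with $k>0$.

We say that $w$ is a \emph{regular level} of $W$ on an interval if every solution of $W(x)=w$ is an interior point of that interval and satisfies $W'(x)\ne0$. These solutions are the turning points. We assume that $w$ is a regular level on $K$ and that $J=\{x\in K\mid W(x)\le w\}$ is a nonempty interval. Then $W<w$ on $J$ except at the turning points. Define
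\begin{equation}\label{action}
A(w)=\int_J\sqrt{w-W}\,dx,\qquad T(w)=\int_J\frac{dx}{\sqrt{w-W}},\qquad
d\sigma=\frac{1_J\,dx}{T(w)\sqrt{w-W}} .
\end{equation}
The \emph{classical mean} of $W$ on the well $J$ is
\[
\alpha(w)=\int W\,d\sigma=w-A(w)/T(w).
\]
For arbitrary real $E$ we put $A(E)=\int_K(E-W)_+^{1/2}dx$. Taking $W$ as a variable near the turning points, one sees that $T$ is continuous near $w$. By Fubini's theorem $A'=T/2$ there, so that
\begin{equation}\label{logder}
(\log A)'(w)=\frac1{2\,(w-\alpha(w))}.
\end{equation}

We shall use Weyl's law in the form
\begin{equation}\label{weyl}
\#\{m\mid\mu_m(g)\le gE\}=\frac k\pi A(E)+o(k),\qquad k\to\infty .
\end{equation}
To obtain it, note that the inequality
\begin{equation}\label{sobolev}
\|u\|_\infty^2\le |K|^{-1}\|u\|^2+2\int_K|uu'|\,dx
\end{equation}
bounds $\int|V||u|^2$ and the boundary terms by $\epsilon\|u'\|^2+C_\epsilon\|u\|^2$. One then applies Dirichlet--Neumann bracketing on a fine subdivision of $K$. The counting function is monotone in $E$ and $A$ is continuous, so \eqref{weyl} is locally uniform in $E$.

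The following lemma is the usual convergence to the classical distribution. We include a proof since $V$ is only integrable.

\begin{lem}\label{measure}
Consider a sequence of triples $(k,E,u)$, with $k\to\infty$ and $E\to w$, where $u$ is a real unit vector in the domain of $H_K(k^2)$. Assume that $f=(H_K(k^2)-k^2E)u$ satisfies $\|f\|=o(k)$. Then $u^2dx\to d\sigma$ weakly, and
\[
e:=k^{-2}u'^2+(E-W)u^2\ \longrightarrow\ \frac2{T(w)}\,(w-W)_+^{1/2}
\]
at every point of $K$.
\end{lem}

\proof The equation reads
\begin{equation}\label{ode}
u''=\big(V-k^2(E-W)\big)u-f .
\end{equation}
Multiplying by $u$, integrating and using \eqref{sobolev}, we get $\|u'\|=O(k)$ and then $\|u\|_\infty=O(k^{1/2})$. Next \eqref{sobolev}, applied to $u'$, gives $\|u'\|_\infty^2\le Ck^3+Ck^{1/2}\|u'\|_\infty$. Thus $\|u'\|_\infty=O(k^{3/2})$. By \eqref{ode},
\begin{equation}\label{energy}
e'=-W'u^2+r,\qquad r=2k^{-2}u'(Vu-f).
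\end{equation}
Write $V=V_1+V_2$ with $V_1$ bounded and $\|V_2\|_{L^1}\le\epsilon$. Then
\[
\|r\|_{L^1}\le Ck^{-1}\big(\|V_1\|_\infty+\|f\|\big)+C\epsilon ,
\]
with $C$ independent of $\epsilon$. Hence $\|r\|_{L^1}\to0$.

The functions $e$ are therefore bounded in $L^1$ and in total variation. By Helly's theorem, any subsequence has a further subsequence along which $e$ converges pointwise and boundedly to a function $e_\infty$, while $u^2dx$ converges weakly to a probability measure $\nu$ on $K$. It is enough to identify these limits. By \eqref{energy},
\begin{equation}\label{transport}
e_\infty'=-W'\nu
\end{equation}
as distributions in the interior of $K$.

Let $\phi\in C^1(K)$. Multiply \eqref{ode} by $k^{-2}\phi u$ and integrate by parts. The boundary conditions give $uu'=O(k)$ at the endpoints, so that
\[
\int_K\phi\,\big(k^{-2}u'^2-(E-W)u^2\big)\,dx=O(k^{-1}).
\]
Thus $k^{-2}u'^2dx\to(w-W)\nu$. This limit is a nonnegative measure, so $\nu$ is carried by $J$. Moreover
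\[
e_\infty\,dx=2(w-W)\,\nu\quad\text{on }K .
\]
In particular $\nu$ is absolutely continuous on the interval $\{W<w\}$. There \eqref{transport} becomes $e_\infty'=-W'e_\infty/(2(w-W))$. It follows that $e_\infty=c\,(w-W)_+^{1/2}$ almost everywhere on $K$, for some constant $c$.

The right-hand side is continuous, so by \eqref{transport} the measure $W'\nu$ has no atom at the turning points. Since $W'\ne0$ there, neither has $\nu$. Hence $\nu=\sigma$ and $c=2/T(w)$. Finally, as $\nu$ has no atoms, \eqref{energy} gives $e_\infty(x)-e_\infty(y)=-\int_y^xW'd\nu$ for all $x,y$. So $e_\infty$ is continuous and the formula holds at every point.
\endproof

\begin{prop}\label{onewell}
Consider a sequence of pairs $(g,m)$ with $g\to+\infty$ and $\mu_m(g)/g\to w$. \newline
$(i)$~One has $\mu_m'(g)\to\alpha(w)$. \newline
$(ii)$~The distance from $\mu_m(g)$ to the rest of the spectrum of $H_K(g)$ tends to infinity.
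\end{prop}

\proof $(i)$~Let $u$ be the real normalized eigenfunction. Then $\mu_m'=\int Wu^2$, and Lemma \ref{measure} applies with $E=\mu_m/g$ and $f=0$.

$(ii)$~Suppose that along a subsequence another eigenvalue $\tilde\mu$ stays at bounded distance from $\mu_m$, and let $v$ be its real normalized eigenfunction. Lemma \ref{measure} applies, with the same $E$, to $u$, $v$ and $(u+v)/\sqrt2$. Fix $x_0$ with $W(x_0)<w$ and consider the vectors
\[
\xi=\big(k^{-1}u',\sqrt{E-W}\,u\big)(x_0),\qquad \zeta=\big(k^{-1}v',\sqrt{E-W}\,v\big)(x_0).
\]
The quantities $|\xi|^2$, $|\zeta|^2$ and $\frac12|\xi+\zeta|^2$ have the same positive limit. So $\xi\cdot\zeta\to0$, and $|\det(\xi,\zeta)|$ has a positive limit. Thus $|u'v-uv'|(x_0)\ge ck$ for some $c>0$. On the other hand this Wronskian vanishes at the endpoints of $K$ and has derivative $(\tilde\mu-\mu_m)uv$. It is therefore bounded by $|\tilde\mu-\mu_m|$, a contradiction.
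\endproof

\section{Tunnelling and branch points}\label{secttunnel}

We return to the operator $H(g)$ on $I$.

\medskip
\noindent{\bf Definition.} We say that $W$ has \emph{two unequal wells} at the level $w$ if
\begin{itemize}
\item[(a)] the set $\{x\in I\mid W(x)\le w'\}$ is compact for some $w'>w$;
\item[(b)] $w$ is a regular level on $I$, and $\{W\le w\}$ has exactly two components $J_1,J_2$;
\item[(c)] the classical means $\alpha_1,\alpha_2$ of $W$ on $J_1,J_2$ are different.
\end{itemize}
\medskip

Let $A_1,A_2$ be the actions \eqref{action} of the two wells. By \eqref{logder}, condition (c) is equivalent to
\begin{equation}\label{ratio}
(A_1/A_2)'(w)\ne0 .
\end{equation}

We assume (a)--(c) for the rest of this section. Choose disjoint compact intervals $K_1,K_2\subset I$, and smaller compact intervals $K_1',K_2'$, so that $K_i$ is a neighborhood of $K_i'$ and $K_i'$ is a neighborhood of $J_i$, relative to $I$. Put $K'=K_1'\cup K_2'$. By (a) there is $\eta>0$ such that
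\begin{equation}\label{barrier}
W\ge w+2\eta\quad\text{on }I\setminus K'.
\end{equation}
Let $H_i(g)$ be the operator on $K_i$, with the given boundary condition at an endpoint of $I$ and the Dirichlet condition at any other endpoint. Section \ref{sectwell} applies to both operators. We denote by $\lambda_0^D(g)\le\lambda_1^D(g)\le\dots$ the eigenvalues of $H_1(g)\oplus H_2(g)$. By the min-max principle $\lambda_n\le\lambda_n^D$ for all $n$. The converse estimate is an instance of the standard decoupling of wells \cite{Agmon,HS}.

\begin{lem}\label{decouple}
There is $c>0$ such that, for all large $g$ and all $n$ with $\lambda_n(g)\le(w+\eta)g$,
\[
0\le\lambda_n^D(g)-\lambda_n(g)\le e^{-c\sqrt g}.
\]
\end{lem}

\proof Let $\rho(x)$ be the distance from $x\in I$ to $K'$. Choose $d>0$ such that $\{\rho\le 2d\}$ lies in the relative interior of $K_1\cup K_2$. Put $\beta=\sqrt\eta/2$ and $\phi=e^{\beta k\min(\rho,d)}-1$.

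Let $\psi$ be a real normalized eigenfunction of $H(g)$ with eigenvalue $\lambda\le(w+\eta)g$. Since $q\ge0$ and $\phi$ vanishes on $K'$, \eqref{barrier} and \eqref{IMS} give
\[
\eta k^2\|\phi\psi\|^2\le q_g[\phi\psi]-\lambda\|\phi\psi\|^2=\int\phi'^2\psi^2\,dx
\le\frac{\eta k^2}2\big(\|\phi\psi\|^2+1\big).
\]
Hence $\|\phi\psi\|\le1$.

Suppose first that $n\le g$. Every unit vector $u$ in the span of $\psi_0,\dots,\psi_n$ then satisfies
\[
\int_{\rho\ge d}|u|^2\,dx\le\epsilon:=(g+1)\,(e^{\beta kd}-1)^{-2}.
\]
Take fixed Lipschitz functions with $\chi^2+\tilde\chi^2=1$, such that $\chi=1$ on $\{\rho\le d\}$ and $\chi=0$ on $\{\rho\ge2d\}$. Put $b[u]=q_g[u]-\lambda_n\|u\|^2$. By \eqref{IMS},
\[
b[\chi u]+b[\tilde\chi u]=b[u]+\int(\chi'^2+\tilde\chi'^2)|u|^2\,dx\le C\epsilon .
\]
Here $b[\tilde\chi u]\ge0$ by \eqref{barrier}, and $\|\chi u\|^2\ge1-\epsilon$. The functions $\chi u$ thus span a subspace of dimension $n+1$ of the form domain of $H_1\oplus H_2$. The min-max principle gives $\lambda_n^D\le\lambda_n+C\epsilon/(1-\epsilon)$, as required.

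The case $n>g$ does not occur for large $g$. Indeed the estimate just proved would then apply to the index $\lfloor g\rfloor$, whereas by \eqref{weyl} the operator $H_1\oplus H_2$ has only $O(\sqrt g)$ eigenvalues below $(w+\eta)g+1$.
\endproof

We next show that the decoupled eigenvalues cross at every sufficiently large index. From now on $A=A_1+A_2$.

\begin{lem}\label{crossing}
For every large $n$ there is $g_n>0$ such that $\lambda_n^D(g_n)=\lambda_{n+1}^D(g_n)$. Denoting this common value by $\Lambda_n$, one can arrange that
\[
g_n\sim\big(\pi n/A(w)\big)^2,\qquad \Lambda_n/g_n\to w .
\]
\end{lem}

\proof Put $\theta=A_1/A$. By \eqref{ratio}, $\theta(w-\epsilon)\ne\theta(w+\epsilon)$ for all small $\epsilon>0$. Fix such an $\epsilon$ and let $g_n^\pm=(\pi n/A(w\pm\epsilon))^2$. Denote by $j_n(g)$ the number of eigenvalues of $H_1(g)$ which do not exceed $\lambda_n^D(g)$. Since $A$ is strictly increasing where it is positive, \eqref{weyl} gives
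\[
\lambda_n^D(g_n^\pm)/g_n^\pm\to w\pm\epsilon,\qquad j_n(g_n^\pm)/n\to\theta(w\pm\epsilon).
\]
Thus $j_n(g_n^+)\ne j_n(g_n^-)$ for large $n$. But $j_n$ is locally constant wherever $\lambda_n^D<\lambda_{n+1}^D$. So these two eigenvalues coincide at some point $g_n$ between $g_n^+$ and $g_n^-$. Letting $\epsilon$ tend to $0$ slowly enough as $n\to\infty$, we obtain the asymptotics of $g_n$. That of $\Lambda_n$ follows from \eqref{weyl}.
\endproof

\begin{prop}\label{branch}
For every large $n$ there is $\tau_n\in\C$ with $\im\tau_n>0$ and $|\tau_n|\le e^{-cn}$, where $c>0$ is independent of $n$, with the following property. The points $g_n+\tau_n$ and $g_n+\bar\tau_n$ are square root branch points of $\lambda_n$ and $\lambda_{n+1}$, and a turn around either of them exchanges these two eigenvalues.
\end{prop}

\proof We write $g=g_n+t$ and first take $t\in[-1,1]$. Each $H_i$ has simple spectrum, so $\Lambda_n$ is an eigenvalue of both $H_1(g_n)$ and $H_2(g_n)$. Let $\mu^{(1)},\mu^{(2)}$ be the corresponding branches. Their derivatives are bounded by the maximum of $W$ on $K_1\cup K_2$, so $\mu^{(i)}(g)/g\to w$ uniformly in $t$. Proposition \ref{onewell} then gives, uniformly in $t$,
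\[
\mu^{(i)}(g_n+t)=\Lambda_n+\alpha_it+o(1).
\]
It also shows that the distance from $\Lambda_n$ to all other eigenvalues of $H_1\oplus H_2$ tends to infinity. So $\mu^{(1)},\mu^{(2)}$ are $\lambda_n^D,\lambda^D_{n+1}$ in some order, and Lemma \ref{decouple} yields
\begin{equation}\label{corner}
(\lambda_{n+1}-\lambda_n)(g_n+t)\to|\alpha_1-\alpha_2|\,|t| .
\end{equation}
At $t=0$ both $\lambda_n$ and $\lambda_{n+1}$ lie in $[\Lambda_n-e^{-c\sqrt{g_n}},\Lambda_n]$, while
\[
\lambda_{n-1}\le\lambda_{n-1}^D,\qquad \lambda_{n+2}\ge\min\big(\lambda_{n+2}^D-1,\ (w+\eta)g_n\big).
\]
Consequently
\begin{equation}\label{isolated}
\Lambda_n-\lambda_{n-1}(g_n)\to\infty,\qquad \lambda_{n+2}(g_n)-\Lambda_n\to\infty .
\end{equation}

We now let $t$ be complex, $|t|<1$. Put $R=2w+2$ and let $|z-\Lambda_n|=R$. For large $n$ the distance from $z$ to the spectrum of $H(g_n)$ is at least $R-1$. Let $M=|H(g_n)-z|^{1/2}$ and $B=W^{1/2}M^{-1}$. Since $0\le W\le H(g_n)/g_n$ as forms,
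\[
\|B\|^2\le\sup_m\frac{\lambda_m(g_n)}{g_n\,|\lambda_m(g_n)-z|}\le\frac1{g_n}+\frac{\Lambda_n+R}{g_n(R-1)}\ \longrightarrow\ \frac w{2w+1}<\frac12 .
\]
With $U$ the unitary factor in the polar decomposition of $H(g_n)-z$, one has
\[
q_{g_n+t}(u,v)-z\langle u,v\rangle=\big\langle(U+tB^*B)Mu,Mv\big\rangle .
\]
The operator $U+tB^*B$ is invertible, so $z$ is not an eigenvalue of $H(g_n+t)$. The Riesz projection for the circle $|z-\Lambda_n|=R$ is therefore holomorphic in $|t|<1$, and it has rank two.

Let $\Delta_n(t)$ be the square of the difference of the two enclosed eigenvalues. It is holomorphic in the unit disc and bounded by $4R^2$. On $(-1,1)$ it equals $(\lambda_{n+1}-\lambda_n)^2$. By \eqref{corner} and Vitali's theorem,
\[
\Delta_n(t)\to(\alpha_1-\alpha_2)^2t^2
\]
locally uniformly in the disc. By Hurwitz's theorem, for large $n$ the function $\Delta_n$ has exactly two zeros in $|t|\le1/2$, counted with multiplicity, and they tend to $0$. Now $\Delta_n$ is strictly positive on $(-1,1)$, because the spectrum is simple for real $g$. The two zeros are thus non-real and conjugate, and in particular simple. Call them $\tau_n,\bar\tau_n$, with $\im\tau_n>0$. The two eigenvalues are a holomorphic function plus or minus $\frac12\sqrt{\Delta_n}$, so a turn around either zero exchanges them.

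Finally write $\Delta_n=(t-\tau_n)(t-\bar\tau_n)h_n$. By the maximum principle $h_n\to(\alpha_1-\alpha_2)^2$ uniformly on $|t|\le1/2$. Since $|\tau_n|^2h_n(0)=\Delta_n(0)\le e^{-2c\sqrt{g_n}}$, the bound on $\tau_n$ follows from Lemma \ref{crossing}, with a new constant $c$.
\endproof

\section{Irreducibility and monodromy}\label{sectmain}

Suppose for a moment that
\begin{equation}\label{gaps}
W\text{ is bounded},\qquad \lambda_{n+1}(0)-\lambda_n(0)\to\infty .
\end{equation}
By the classical eigenvalue asymptotics this always holds when $I$ is compact. For $|g|<R$ the spectrum of $H(g)$ lies in the discs of radius $R\|W\|_\infty$ centered at the $\lambda_n(0)$. All but finitely many of these discs are disjoint from the others, and each such disc contains one simple eigenvalue, holomorphic in $g$. The remaining eigenvalues are the roots of a monic polynomial whose discriminant does not vanish at $g=0$. Hence the set $\mathcal B$ of those $g$ for which there is a multiple eigenvalue is closed and discrete, and it does not meet $\R$. Continuation along loops in $\C\setminus\mathcal B$ based at $0$ defines the \emph{monodromy group} $G$. It consists of permutations of $\N$ with finite support.

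We can now state and prove our main result.

\begin{thm}\label{main}
Assume {\rm(H1)} and {\rm(H2)}, and assume that $W$ has two unequal wells at some level. \newline
$(i)$~The spectral curve $X$ is irreducible. Every eigenvalue $\lambda_n(g)$ is an analytic continuation of the lowest one $\lambda_0(g)$. \newline
$(ii)$~If moreover \eqref{gaps} holds, then $G$ contains every even permutation of $\N$ with finite support.
\end{thm}

\proof $(i)$~Analytic continuation of an eigenvalue stays in one irreducible component. By Proposition \ref{branch}, a single component $Y$ thus contains $\Gamma_n$ for all large $n$. Any other component would contain only finitely many $\Gamma_n$, contrary to Lemma \ref{infinite}. So $X=Y$.

The smooth part of $X$ is then a connected Riemann surface. It remains connected after removal of the discrete set of critical points of the function $g$. A path in it from $(0,\lambda_0(0))$ to $(0,\lambda_n(0))$ projects to a loop along which $\lambda_0$ continues to $\lambda_n$.

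$(ii)$~By $(i)$ the group $G$ is transitive. The theorem of Jordan and Wielandt \cite[\S 8.3]{DM} states that a primitive group of finitely supported permutations of an infinite set contains all the even ones. So it suffices to prove that $G$ is primitive.

Suppose that $G$ preserves a partition of $\N$ into at least two blocks of common size $b\ge2$. Some element of $G$ moves one block onto another and has finite support, so $b$ is finite. Let $p(n)\in\{0,\dots,b-1\}$ be the number of elements smaller than $n$ in the block of $n$. Each of these $b$ values is taken infinitely often.

For large $n$ consider the following loop. It runs along the real axis to $g_n$, turns once around $g_n+\tau_n$ but not around $g_n+\bar\tau_n$ within $|g-g_n|<1/2$, and returns along the real axis. The resulting permutation $\pi_n$ exchanges $n$ and $n+1$. It also preserves $\{0,\dots,n-1\}$, by \eqref{isolated} and the boundedness of $W$. If $n$ and $n+1$ lie in different blocks, then $\pi_n$ maps the first block onto the second, whence $p(n+1)=p(n)$. If they lie in the same block, then $p(n+1)=p(n)+1$. So $p$ is eventually nondecreasing, a contradiction.
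\endproof

\begin{cor}
Under the hypotheses of Theorem \ref{main}$\,(ii)$, the germs at $g=0$ of $\lambda_0,\lambda_1,\dots$ are algebraically independent over the field of meromorphic functions on $\C$.
\end{cor}

\proof Let $P(g;\lambda_0,\dots,\lambda_m)=0$ be a polynomial relation. The group $G$ is $(m+1)$-fold transitive, so $P(g;\lambda_{n_0},\dots,\lambda_{n_m})=0$ for all distinct indices $n_0,\dots,n_m$. Thus $P$ vanishes on a product of $m+1$ infinite subsets of the field of meromorphic germs, and $P=0$.
\endproof

\section{Generic perturbations and the case of one critical point}\label{sectgeneric}

We now drop the normalization $\inf W=0$. Local extrema are understood relative to $I$, so that they may occur at endpoints which belong to $I$.

\begin{lem}\label{minima}
Suppose that $\{W\le w_0\}$ is compact and contains finitely many critical points of $W$. Suppose also that $W$ has at least two local minima in $\{W<w_0\}$, and that its values at these minima are pairwise distinct. Then $W$ has two unequal wells at some level.
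\end{lem}

\proof Let $m_1<m_2$ be the two lowest of these values, attained at $x_1$ and $x_2$. For small $\epsilon>0$, every $w\in(m_2,m_2+\epsilon)$ is a regular level, lying below $w_0$ and below all the other local minima. Each component of $\{W\le w\}$ contains a local minimum, so there are at most two components. The minimum $x_2$ is strict, so its component shrinks to $x_2$ as $w\downarrow m_2$. Thus, after decreasing $\epsilon$, there are exactly two. As $w\downarrow m_2$ one has $A_2(w)\to0$, while $A_1(w)$ stays bounded away from $0$. Hence $A_1/A_2$ is not constant, and \eqref{ratio} holds at some level.
\endproof

For example, let $I=\R$ and let $W$ be a quartic polynomial with two minima of different depths. Then $X$ is irreducible for every locally integrable $V$ such that $V/x^4\to+\infty$. If $W$ is bounded and satisfies the hypothesis of the lemma, it is enough that $V\to+\infty$, which includes the harmonic oscillator.

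On a compact interval we may also replace $(g,W)$ by $(-g,-W)$. This gives the following two results.

\begin{thm}\label{generic}
Let $W\in C^1[0,1]$ be real and not monotone, with finitely many critical points. Assume that its values at its local extrema, endpoints included, are pairwise distinct. Then for every real $V\in L^1(0,1)$ and all real separated boundary conditions, both conclusions of Theorem \ref{main} hold.
\end{thm}

\proof The function $W$ has at least three local extrema, and minima and maxima alternate. So $W$ or $-W$ has at least two local minima. Apply Lemma \ref{minima} and Theorem \ref{main}.
\endproof

The hypothesis holds for all non-monotone Morse functions with noncritical endpoints whose critical values and endpoint values are pairwise distinct. These form an open dense subset of the set of non-monotone functions in $C^2[0,1]$. For a single well or a single barrier we obtain a necessary and sufficient condition.

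\begin{thm}\label{single}
Let $W\in C^2[0,1]$ be real, with exactly one critical point $x_0$ in $(0,1)$, and let $W''(x_0)\ne0$. The following conditions are equivalent. \newline
$(i)$~$X$ is irreducible for every real $V\in L^1(0,1)$ and all real separated boundary conditions. \newline
$(ii)$~$X$ is irreducible for $V=0$ with Dirichlet conditions. \newline
$(iii)$~The functions $W(x)$ and $W(1-x)$ are not identical.
\end{thm}

\proof Clearly $(i)$ implies $(ii)$. If $W$ is symmetric, the operator in $(ii)$ splits into its even and odd parts. Then $X$ is the union of their two spectral curves, each of which is a proper subset. So $(ii)$ implies $(iii)$.

Suppose now that $(i)$ fails. We may assume that $x_0$ is a maximum. Put $m=\max(W(0),W(1))$ and $M=W(x_0)$. Every $w\in(m,M)$ is a regular level with exactly two wells,
\[
J_1=[0,\ell_1(w)],\qquad J_2=[1-\ell_2(w),1].
\]
By Theorem \ref{main}, condition \eqref{ratio} fails at all these levels. So $A_1=\gamma A_2$ on $(m,M)$ for a constant $\gamma>0$. As $w\downarrow m$ one of the two actions tends to $0$, hence both do, and $W(0)=W(1)=m$. By Fubini's theorem
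\[
A_i(w)=\frac12\int_m^w\frac{\ell_i(s)}{\sqrt{w-s}}\,ds .
\]
The Abel transform is injective, so $\ell_1=\gamma\ell_2$ on $(m,M)$. Letting $w\uparrow M$ we get $x_0=\gamma(1-x_0)$, and therefore
\[
x_0-\ell_1(w)=\gamma\,\big(1-\ell_2(w)-x_0\big).
\]
As $w\uparrow M$, both $x_0-\ell_1(w)$ and $1-\ell_2(w)-x_0$ are asymptotic to $\sqrt{2(M-w)/|W''(x_0)|}$. Thus $\gamma=1$ and $\ell_1=\ell_2$, which means that $W(x)=W(1-x)$. So $(iii)$ implies $(i)$.
\endproof

\section{Final remarks}\label{sectrems}

We close with three comments on the scope of Theorem \ref{main}.

\subsection{Even operators}
Suppose that $I$, $V$, $W$ and the boundary conditions are invariant under $x\mapsto-x$. Then $X$ is the union of the spectral curves of the Neumann and Dirichlet problems on $I\cap[0,\infty)$. If the restriction of $W$ to this half-interval has two unequal wells, Theorem \ref{main} applies to both. So $X$ has exactly two components, formed by the even and by the odd eigenvalues, as in the picture of Bender and Wu.

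\subsection{Three wells}
Symmetric double wells show that condition (c) cannot be omitted. Nor can one replace two wells by three wells with pairwise distinct means. Take $I=[0,1]$ with Dirichlet conditions, $V=0$, and $W(x)=-\cos4\pi(x-a)$ with $a>0$ small. At the level $0$ there are three wells. The middle one is complete. The first is a half well with a short piece added at the bottom, and the third is a half well with that piece removed. Hence $\alpha_1<\alpha_2<\alpha_3$. Since $W$ has period $1/2$, every Dirichlet eigenfunction on $[0,1/2]$ extends to one on $[0,1]$. So $X$ contains the spectral curve of $[0,1/2]$. The latter misses the point $(0,\pi^2)\in X$, and $X$ is reducible.

\subsection{Cases not covered}
Our argument needs two families of eigenvalues with different velocities. It does not apply when $W$ is monotone, nor when $W$ is symmetric with one critical point and $V$ is not symmetric. Lemma \ref{infinite} remains valid in these cases and shows that every eigenvalue has infinitely many branches. We do not decide there whether $X$ is irreducible for arbitrary integrable $V$.

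\end{document}
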